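\documentclass[12pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ddc}{dd^c}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\psh}{\operatorname{PSH}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Det}{\operatorname{det}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mom}{\mathfrak{m}}

\title{Geometric quantization of the K-energy:\\ constant scalar curvature metrics from random points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
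\maketitle

\noindent\textbf{Abstract.}
Using Slater determinants, we attach to any polarized manifold $(X,L)$ an explicit sequence of anticanonical $\mathbb{Q}$-divisors on powers of $X$.
We prove that their log canonical thresholds compute the coercivity threshold of the Mabuchi K-energy, with a polynomial rate.
In particular, when the automorphism group is finite, they decide whether $c_1(L)$ contains a K\"ahler metric of constant scalar curvature.
If it does, the divisors define canonical point processes which satisfy a large deviation principle governed by the K-energy, and the hypersurface through the random points converges to that metric.
The criterion and the convergence are also established in the presence of continuous automorphisms.

\tableofcontents

\section{Introduction}

The purpose of this article is to carry geometric quantization over to the Mabuchi K-energy, and in this way to detect and to construct K\"ahler metrics of constant scalar curvature (cscK) from finite configurations of points.
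Throughout, $X$ is a connected complex projective manifold of dimension $n\geq 1$, $L$ is an ample line bundle on it, and
\begin{equation}
	N=N_k:=\dim H^0(X,kL).
\end{equation}
We write $G$ for the identity component of $\operatorname{Aut}(X,L)/\mathbb{C}^*$.

Geometric quantization replaces metrics on $L$ by norms on $H^0(X,kL)$.
It recovers the geodesics and the distances of Mabuchi geometry, by the works of Phong--Sturm \cite{PS}, Chen--Sun \cite{CS}, Berndtsson \cite{BernP} and Darvas--Lu--Rubinstein \cite{DLR}.
Finski \cite{Fin} extended this picture to big line bundles by working with sup-norms; for the $d_1$-distance, his theorem contains the formula of Berman--Boucksom \cite{BBo} for the Monge--Amp\`ere energy.
These results concern a fixed pair of metrics.
The cscK problem, for which Mabuchi geometry was created, depends instead on the growth of the K-energy at infinity \cite{BDL2,CC}.
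To decide it by quantization, one needs errors that are controlled on the whole space of metrics at once.

We now describe our quantization.
If $s_1,\dots,s_r$ is a basis of sections of a line bundle $F$, its \emph{Slater determinant} is $\Det_F(x_1,\dots,x_r):=\det(s_a(x_b))$.
The divisor $D_F\subset X^r$ of $\Det_F$ is independent of the basis.
Let $\beta$ be a positive integer such that $\beta L+K_X$ is ample.
For large $k$, let $j$ be the largest integer for which
\begin{equation}\label{eq_F}
	F:=j(\beta L+K_X)\quad\text{satisfies}\quad r:=\dim H^0(X,F)\leq N .
\end{equation}
Each subset $\Gamma\subset\{1,\dots,N\}$ with $r$ elements gives a projection $\mathrm{pr}_\Gamma:X^N\to X^r$, $x\mapsto x_\Gamma$.
We put
\begin{equation}\label{eq_Delta}
	\Delta_{k,\beta}:=\frac{\beta}{k}\,D_{kL}-w\sum_{|\Gamma|=r}\mathrm{pr}_\Gamma^*D_F,
	\qquad w:=\frac1j\binom{N-1}{r-1}^{-1}.
\end{equation}
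In each variable, this $\mathbb{Q}$-divisor has class $\beta L-(\beta L+K_X)=-K_X$.
Consequently,
\begin{equation}\label{eq_Xi}
	\Xi_{k,\beta}:=|\Det_{kL}(x)|^{-2\beta/k}\prod_{|\Gamma|=r}|\Det_F(x_\Gamma)|^{2w}
\end{equation}
is a measure on $X^N$.
Up to a constant factor, it depends only on $X$, $L$, $k$ and $\beta$.

The divisor $\Delta_{k,\beta}$ need not be effective.
Its log canonical threshold $\lct(X^N,\Delta_{k,\beta})\in\,]0,+\infty]$ is the supremum of the $\gamma\geq0$ such that all log discrepancies of $(X^N,\gamma\Delta_{k,\beta})$ are positive.
It exceeds $1$ exactly when $\Xi_{k,\beta}$ has finite mass.

On the analytic side, Yau's theorem identifies K\"ahler metrics in $c_1(L)$ with smooth volume forms $\nu$ of mass one.
We view the K-energy $\cM$ as a function of $\nu$, and denote by $\Ent(\nu)$ the entropy relative to a fixed volume form.
The \emph{coercivity threshold}
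\begin{equation}
	\sigma(X,L):=\sup\big\{s\leq1:\ \cM-s\Ent\text{ is bounded from below}\big\}
\end{equation}
is a real number which does not depend on the reference data.

\begin{thm}\label{thm_lct}
	There are $C,\beta_0>0$, depending only on $(X,L)$, such that for all integers $k,\beta$ with $\beta_0\leq\beta\leq k^{1/(n+6)}$, we have
	\begin{equation}\label{eq_kappa}
		\Big|1-\frac{1}{\lct(X^N,\Delta_{k,\beta})}-\sigma(X,L)\Big|\leq C\kappa,
		\qquad \kappa:=\beta^{-1/2^n}+\beta k^{-1/(n+6)}.
	\end{equation}
	In particular, if integers $\beta_k$ are chosen so that $\kappa\to0$, the following are equivalent:
	\begin{enumerate}
		\item[a)] the class $c_1(L)$ contains a cscK metric and $G$ is trivial;
		\item[b)] $\lim_{k\to\infty}\lct(X^N,\Delta_{k,\beta_k})>1$.
	\end{enumerate}
\end{thm}

We call such a sequence $\beta_k$ \emph{admissible}; an example is $\beta_k=\lceil\log k\rceil$.

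\begin{rem}
	a) Versions of the Yau--Tian--Donaldson correspondence for cscK metrics were proved by Boucksom--Jonsson \cite{BJ2}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tru}, following work of Li \cite{Li}.
	They ask for an inequality over all test configurations or all models.
	Theorem \ref{thm_lct} involves one explicit divisor at each level, and its proof uses none of these results.
	By (\ref{eq_kappa}), condition a) holds as soon as $1-1/\lct(X^N,\Delta_{k,\beta})>C\kappa$ for a \emph{single} pair $(k,\beta)$ in the stated range, and conversely a) produces such a pair.

	b) Paul \cite{Paul} described algebraically the restriction of the K-energy to the Fubini--Study metrics of a given level.
	In (\ref{eq_kappa}), one level controls the K-energy of all metrics.

	c) For $(X,L)=(\mathbb{P}^1,\mathcal{O}(1))$, the divisor $\Delta_{k,\beta}$ is $2/k$ times the sum of the diagonals.
	Its threshold is $k/(k+1)$, in agreement with $\sigma(X,L)=0$.
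	We do not expect the exponents in (\ref{eq_kappa}) to be sharp.
\end{rem}

Our second result recovers the metric itself.
For $x\in X^N$, let $\delta_x:=\frac1N\sum\delta_{x_i}$ be the empirical measure.
For general $x$, exactly one divisor $Y_x\in|kL|$ passes through $x_1,\dots,x_{N-1}$.
We extend $\cM$ to the space $\cP(X)$ of probability measures as in Section \ref{sect_energy}.

\begin{thm}\label{thm_conv}
	Assume that $G$ is trivial and that $c_1(L)$ contains a cscK metric $\omega_*$, with normalized volume form $\nu_*$.
	Let $\beta_k$ be admissible.
	Then $\Xi_{k,\beta_k}$ has finite mass for large $k$, and the probability measures $\PP_k$ proportional to it have the following properties.
	\begin{enumerate}
		\item[a)] The laws of $\delta_x$ satisfy a large deviation principle on $\cP(X)$ with speed $N$ and rate function $\cM-\min\cM$.
		\item[b)] In probability, $\delta_x\to\nu_*$ and $\frac1k[Y_x]\to\omega_*$ weakly. In particular, as currents,
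		\begin{equation}\label{eq_formula}
			\omega_*=\lim_{k\to\infty}\frac1k\int_{X^N}[Y_x]\,d\PP_k(x).
		\end{equation}
	\end{enumerate}
\end{thm}

\begin{rem}
	a) The idea of obtaining canonical metrics from Slater determinants is due to Berman \cite{B1,B2}, who developed it for K\"ahler--Einstein metrics.
	For $L=K_X$ and $\beta=0$, formula (\ref{eq_Xi}) gives the process for which he proved a large deviation principle.
	For $L=-K_X$ and $\beta=1$, with the second factor omitted, it gives the process defining his Gibbs stability; see \cite{XZ} for the related conjectures.
	Fujita--Odaka \cite{FO} proved that uniform Gibbs stability implies uniform K-stability.
	An analytic counterpart is in \cite{B3}, and a coupled version in \cite{AN}.
	We know of no earlier point process for the cscK equation in a general polarization.

	b) Under the hypotheses of Theorem \ref{thm_conv}, Donaldson \cite{Don1} showed that $\omega_*$ is a limit of balanced metrics.
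	These solve a nonlinear equation at each level, and his converse statement assumes their convergence.
	The approximations in (\ref{eq_formula}) are explicit integrals.
\end{rem}

We finally allow continuous automorphisms.
Assume that $G$ is reductive and that the Futaki invariant vanishes; both conditions are necessary for the existence of a cscK metric.
Fix a maximal compact subgroup $U\subset G$ and a $U$-invariant K\"ahler form $\omega\in c_1(L)$.
For $\nu\in\cP(X)$, let $\mom(\nu)$ be the $\nu$-average of the moment map of $U$, normalized so that its $\omega^n$-average is zero.
Let $(X^N)^{ss}$ be the set of points whose $G$-orbit closure meets $\{x:\mom(\delta_x)=0\}$.
By the Kempf--Ness theorem, this is the semistable locus of geometric invariant theory for the corresponding $\mathbb{Q}$-linearization, and it is Zariski open.

\begin{thm}\label{thm_aut}
	In this setting, let $\beta_k$ be admissible.
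	Then $c_1(L)$ contains a cscK metric if and only if
	\begin{equation}\label{eq_ss}
		\liminf_{k\to\infty}\lct\big((X^N)^{ss},\Delta_{k,\beta_k}\big)>1 .
	\end{equation}
	If so, exactly one cscK metric $\omega_*$ satisfies $\mom(\nu_*)=0$.
	The restriction of $\Xi_{k,\beta_k}$ to the set $\{|\mom(\delta_x)|\leq k^{-1/3}\}$ then has finite mass for large $k$, and Theorem \ref{thm_conv}b) holds for its normalization.
\end{thm}

\begin{rem}
	We borrow the use of the semistable locus and of a moment constraint from Andreasson--Berman--Svensson \cite{ABS}, who introduced them for Fano manifolds.
\end{rem}

Let us indicate how the proofs go.
Boucksom--Jonsson \cite{BJ1} observed that $\cM-\Ent$ is the derivative of the pluricomplex energy of a measure when the polarization moves in the direction $K_X$.
The divisor (\ref{eq_Delta}) imitates the difference quotient with step $1/\beta$.
Its two terms are large and have opposite signs.
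We must therefore compare both of them with the energy of \emph{the same} measure, up to a small multiple of the entropy, however large the entropy may be.

One inequality follows from positivity of direct images.
The other is the core of the article.
A Slater determinant is a product of Gram--Schmidt factors, and the section vanishing at all points but one bounds every factor from below.
Hence a configuration is almost extremal for the weight defined by this section.
That weight depends on the configuration, so we replace it by an approximation of much lower degree, which can be specified at a negligible cost in entropy.

Section \ref{sect_prel} gathers the analytic background.
In Section \ref{sect_quant}, we prove quantization estimates with uniform errors.
Section \ref{sect_slater} compares Slater determinants with the energy and with the K-energy.
The three theorems above are deduced in Section \ref{sect_appl}.

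\medskip
\noindent\textbf{Notation.}
We set $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$ and fix a metric on $L$ with curvature $\omega>0$.
Let $\mu:=\omega^n/\int\omega^n$ and $\rho:=\operatorname{Ric}\omega\in c_1(X)$.
The bundle $K_X$ carries the metric induced by $\mu$, of curvature $-\rho$.
We choose $t_0>0$ with $-\omega/2\leq t_0\rho\leq\omega/2$, and for $t\in[0,t_0]$ we put
\begin{equation}
	\omega_t:=\omega-t\rho,\qquad \omega_{t,\varphi}:=\omega_t+\ddc\varphi,\qquad V_t:=\int_X\omega_t^n .
\end{equation}
Thus $\omega/2\leq\omega_t\leq2\omega$.
Product measures are written $\nu^r$, and $\delta_x$ denotes the empirical measure of a point $x$ in any power of $X$.
The letter $C$ stands for a positive constant which may change from line to line.
Unless stated otherwise, it depends only on $(X,L,\omega)$, as do the constants in $O(\cdot)$.

\section{Preliminaries from probability and pluripotential theory}\label{sect_prel}

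Section \ref{sect_ent} deals with entropy, and Section \ref{sect_energy} with the energy and the K-energy.
In Section \ref{sect_var}, we express the K-energy through a difference quotient.

\subsection{Entropy}\label{sect_ent}

We set $\Ent(\nu)=\int\log(d\nu/d\mu)\,d\nu$ if $\nu\in\cP(X)$ is absolutely continuous, and $\Ent(\nu)=+\infty$ otherwise.
For a probability measure $\PP$ on $X^r$, let $S(\PP)$ be its entropy relative to $\mu^r$, divided by $r$.
Its \emph{mean} is $\overline{\PP}:=\int\delta_x\,d\PP(x)\in\cP(X)$.
Entropy is convex, and superadditive with respect to marginals, so that
\begin{equation}\label{eq_mean}
	\Ent(\overline{\PP})\leq S(\PP),\qquad S(\nu^r)=\Ent(\nu).
\end{equation}
If $A\subset X^r$ is a Borel set and $e^{\epsilon|f|}$ is integrable for some $\epsilon>0$, the Gibbs variational principle reads
\begin{equation}\label{eq_gibbs}
	\frac1r\log\int_Ae^{rf}d\mu^r=\sup\Big\{\int f\,d\PP-S(\PP):\ \PP(A)=1,\ S(\PP)<\infty\Big\}.
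\end{equation}

\subsection{Energy of measures and the K-energy}\label{sect_energy}

For $\omega_t$-psh functions $\varphi,\psi$ of finite energy, put $\MA_t(\varphi):=\omega_{t,\varphi}^n/V_t$ and
\begin{equation}\label{eq_E}
	\begin{aligned}
	E_t(\varphi)&:=\frac{1}{(n+1)V_t}\sum_{i=0}^n\int\varphi\,\omega_{t,\varphi}^i\wedge\omega_t^{n-i},\\
	I_t(\varphi,\psi)&:=\int(\varphi-\psi)\big(\MA_t(\psi)-\MA_t(\varphi)\big).
	\end{aligned}
\end{equation}
The energy of $\nu\in\cP(X)$ is $E_t^*(\nu):=\sup_\varphi(E_t(\varphi)-\int\varphi\,d\nu)\geq0$, where $\varphi$ runs over bounded $\omega_t$-psh functions.
For continuous $\psi$, the largest $\omega_t$-psh function below $\psi$ is denoted by $P_t\psi$.
Clearly,
\begin{equation}\label{eq_leg}
	E_t(P_t\psi)-\int\psi\,d\nu\leq E_t^*(\nu).
\end{equation}
We use the following known facts.

\smallskip
\noindent(P1) \cite{Tian87} There is $\alpha>0$ such that $\int e^{-\alpha u}d\mu\leq C$ for all $u\in\psh(X,2\omega)$ with $\sup u=0$.
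By (\ref{eq_gibbs}), this gives $E_t^*\leq C(1+\Ent)$.

\smallskip
\noindent(P2) \cite{BBGZ} If $E_t^*(\nu)<\infty$, there is a unique potential $\varphi=\varphi_{t,\nu}$ of finite energy with $\MA_t(\varphi)=\nu$ and $\sup\varphi=0$.
It satisfies $E_t^*(\nu)=E_t(\varphi)-\int\varphi\,d\nu$, and for every bounded $\omega_t$-psh function $\psi$,
\begin{equation}\label{eq_IJ}
	\frac{I_t(\varphi,\psi)}{n+1}\leq E_t^*(\nu)-E_t(\psi)+\int\psi\,d\nu\leq I_t(\varphi,\psi).
\end{equation}
Taking $\psi=0$ and using (P1), we get $0\leq-E_t(\varphi)\leq-\int\varphi\,d\nu\leq C(1+E_t^*(\nu))$.

\smallskip
\noindent(P3) \cite[Theorem 1.8, Lemma 1.9]{BBEGZ} The function $I_t$ satisfies the triangle inequality up to a dimensional factor.
Moreover, with $a:=2^{-n}$ and $\|df\|_\chi^2:=\int df\wedge d^cf\wedge\omega_{t,\chi}^{n-1}$,
\begin{equation}
	\|d(\varphi-\psi)\|_\chi^2\leq C\,I_t(\varphi,\psi)^{2a}\big(I_t(\varphi,\chi)+I_t(\psi,\chi)\big)^{1-2a}.
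\end{equation}

\noindent(P4) \cite[Theorem 2.17]{BBEGZ} If $\nu_i\to\nu$ weakly and $\Ent(\nu_i)$ is bounded, then $E_t^*(\nu_i)\to E_t^*(\nu)$ and $I_t(\varphi_{t,\nu_i},\varphi_{t,\nu})\to0$.

\smallskip
\noindent(P5) For $p\geq1$ and bounded $\varphi\in\psh(X,\omega_t)$ with $\sup\varphi=0$,
\begin{equation}\label{eq_MT}
	\log\int e^{-p\varphi}d\mu\leq-Cp^{n+1}E_t(\varphi)+C.
\end{equation}
For the integral form $2\omega$, this is the Moser--Trudinger inequality of Berman--Berndtsson \cite[Theorem 1.1]{BB2}.
It implies (\ref{eq_MT}) uniformly in $t$.
Indeed, $2\omega\leq4\omega_t$ and $0\leq2\omega+\ddc\varphi\leq\omega_{t,\varphi}+3\omega_t$, so the energy of $\varphi$ relative to $2\omega$ is at least $CE_t(\varphi)$.

\smallskip
The formula for $E_t(\varphi)$ makes sense for any smooth $\varphi$.
We write $\dot E_t(\varphi)$ for its derivative in $t$; it does not change when a constant is added to $\varphi$.
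The differential of $\dot E_0$ at $\varphi$ is
\begin{equation*}
	\partial_t\MA_t(\varphi)|_{t=0}=V_0^{-1}\big(\bar s\,\omega_{0,\varphi}^n-n\rho\wedge\omega_{0,\varphi}^{n-1}\big),
	\qquad \bar s:=nV_0^{-1}\textstyle\int\rho\wedge\omega^{n-1}.
\end{equation*}
So the Chen--Tian formula for the K-energy takes the form
\begin{equation}\label{eq_CT}
	\cM(\nu)=\Ent(\nu)+R(\nu),\qquad R(\nu):=\dot E_0(\varphi_{0,\nu}).
\end{equation}
By \cite{BDL1} and (P4), $R$ extends to measures of finite entropy and is weakly continuous on each sublevel set of $\Ent$.
Every measure of finite entropy is a weak limit of smooth volume forms whose entropies converge to its own.
Inequalities between $\Ent$, $R$ and $E_t^*$ therefore extend from smooth volume forms to measures of finite entropy.
We set $\cM=+\infty$ where $\Ent=+\infty$.

\begin{thm}[Berman--Berndtsson \cite{BB1}, Berman--Darvas--Lu \cite{BDL2}, Chen--Cheng \cite{CC}]\label{thm_CC}
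	The class $c_1(L)$ contains a cscK metric if and only if $\cM$ is $G$-invariant and, for some $\epsilon,C>0$,
	\begin{equation}\label{eq_coer}
		\cM(\nu)\geq\epsilon\inf_{g\in G}E_0^*(g_*\nu)-C\qquad\text{for all smooth volume forms }\nu\in\cP(X).
	\end{equation}
	In this case, the minimizers of $\cM$ on $\cP(X)$ are the volume forms of cscK metrics, and they form one $G$-orbit.
	An inequality $\cM\geq\epsilon E_0^*-C$ holds if and only if a cscK metric exists and $G$ is trivial.
\end{thm}

\subsection{Variation of the polarization}\label{sect_var}

The results of this section are due to Boucksom--Jonsson \cite{BJ1}.
We include proofs because we need their quantitative form.

\begin{lem}\label{lem_holder}
	For smooth $\omega_t$-psh functions $\varphi,\psi$ and $\Lambda:=1+I_t(\varphi,0)+I_t(\psi,0)$, we have
	\begin{equation}
		|\dot E_t(\varphi)-\dot E_t(\psi)|\leq C\,I_t(\varphi,\psi)^a\Lambda^{1-a}.
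	\end{equation}
\end{lem}
\begin{proof}
	We may assume that $f:=\varphi-\psi$ has $\mu$-average zero.
	Put $\chi:=(\varphi+\psi)/3$, so that $3\omega_{t,\chi}=\omega_t+\omega_{t,\varphi}+\omega_{t,\psi}$.
	The concavity of $E_t$ and (\ref{eq_IJ}) for $\nu=\MA_t(0)$ give $I_t(\chi,0)\leq C\Lambda$.
	By (P3),
	\begin{equation*}
		\|d\varphi\|_\chi+\|d\psi\|_\chi\leq C\Lambda^{1/2},\qquad\|df\|_\chi\leq C\,I_t(\varphi,\psi)^a\Lambda^{1/2-a}.
	\end{equation*}
	Differentiate in $t$ the identity $E_t(\varphi)-E_t(\psi)=\frac{1}{(n+1)V_t}\sum_i\int f\,\omega_{t,\varphi}^i\wedge\omega_{t,\psi}^{n-i}$, and write $\rho=(\omega-\omega_{t_0})/t_0$.
	We obtain a combination, with bounded coefficients, of integrals $\int f\,\Theta$, where $\Theta$ is a product of $n$ forms among $\omega_{t,\varphi}$, $\omega_{t,\psi}$, $\omega$, $\omega_{t_0}$.
	These forms are closed, semipositive and bounded by $C\omega_{t,\chi}$.
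	By integration by parts and the Cauchy--Schwarz inequality, replacing one factor $\omega_{t,\varphi}$ or $\omega_{t,\psi}$ by $\omega_t$ changes $\int f\,\Theta$ by at most $C\|df\|_\chi\Lambda^{1/2}$.
	Once all of them are replaced, the integral is $O(\|df\|_\chi)$ by the Poincar\'e inequality.
\end{proof}

Taking $\psi=0$, we find
\begin{equation}\label{eq_Rbound}
	|R|\leq C(1+E_0^*)\leq C(1+\Ent).
\end{equation}
It follows that, on any set of measures, $\cM\geq\epsilon E_0^*-C$ for some $\epsilon,C>0$ if and only if $\cM\geq s\Ent-C$ for some $s,C>0$.
For the direct implication, one takes a convex combination with $\cM\geq\Ent-C(1+E_0^*)$.
Thus, by Theorem \ref{thm_CC}, condition a) of Theorem \ref{thm_lct} is equivalent to $\sigma(X,L)>0$.

\begin{prop}\label{prop_diff}
	For $t\in[0,t_0]$ and $\nu$ of finite entropy, we have
	\begin{equation}
		|E_t^*(\nu)-E_0^*(\nu)-tR(\nu)|\leq Ct^{1+a}(1+\Ent(\nu)).
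	\end{equation}
\end{prop}
\begin{proof}
	We may assume that $\nu$ is a smooth volume form.
	Put $\Lambda:=1+\Ent(\nu)$, $\varphi_t:=\varphi_{t,\nu}$ and $e(t):=E_t^*(\nu)$.
	By Yau's theorem and the implicit function theorem, $\varphi_t$ is smooth and, modulo constants, depends smoothly on $t$.
	As $\MA_t(\varphi_t)=\nu$, we get $e'(t)=\dot E_t(\varphi_t)$.
	This is $O(\Lambda)$ by Lemma \ref{lem_holder}, (P1) and (P2).

	The function $\psi_t:=(1-t/2t_0)\varphi_0$ is $\omega_t$-psh.
	The map $(t,y)\mapsto V_tE_t(y\varphi_0)$ is a polynomial.
	Its coefficients are combinations of the integrals $\int\varphi_0\,\omega_{0,\varphi_0}^i\wedge\omega^l\wedge\rho^{n-i-l}$, which are $O(|E_0(\varphi_0)|)=O(\Lambda)$.
	Therefore
	\begin{equation*}
		E_t(\psi_t)-\int\psi_t\,d\nu=e(0)+O(t\Lambda)=e(t)+O(t\Lambda),\qquad\dot E_t(\psi_t)=R(\nu)+O(t\Lambda).
	\end{equation*}
	By (\ref{eq_IJ}), the first estimate gives $I_t(\varphi_t,\psi_t)\leq Ct\Lambda$.
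	Then (P3), Lemma \ref{lem_holder} and the second estimate give $|e'(t)-R(\nu)|\leq Ct^a\Lambda$.
	It remains to integrate in $t$.
\end{proof}

\section{Geometric quantization with uniform errors}\label{sect_quant}

This section provides two one-sided versions of the Berman--Boucksom formula, with errors that grow at most linearly with the weight.
Here and in Sections \ref{sect_point} and \ref{sect_prod}, we consider any line bundle
\begin{equation}\label{eq_gen}
	F=qL+jK_X,\qquad t:=j/q\in[0,t_0],
\end{equation}
with $q$ larger than a fixed constant.
Its curvature is $q\omega_t$.
We put $r:=\dim H^0(X,F)$, take an $L^2(\mu)$-orthonormal basis $s_1,\dots,s_r$, and define
\begin{equation}
	B_F:=\sum_b|s_b|^2,\qquad\cE_F(x):=-\frac{1}{qr}\log|\Det_F(x)|^2,\quad x\in X^r.
\end{equation}

\subsection{The Bergman kernel}

We need Tian's theorem \cite{Tian90} uniformly over the bundles (\ref{eq_gen}), so we recall its proof.

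\begin{lem}\label{lem_berg}
	We have $r=(1+O(1/q))\,q^nV_t/n!$, and
	\begin{equation}
		B_F\,\mu/r=(1+O(1/q))\MA_t(0),\qquad\omega_t+q^{-1}\ddc\log B_F\leq(1+C/q)\,\omega_t.
	\end{equation}
\end{lem}
\begin{proof}
	Fix $y\in X$.
	On a ball of uniform size around $y$, choose normal coordinates $z$ for $\omega_t$ and a frame $e$ of $F$ with $|e(y)|=1$ and
	\begin{equation*}
		|e|^2d\mu=c_y\exp\big(-q|z|^2+O(q|z|^4+|z|^2)\big)\,dV(z).
	\end{equation*}
	Monomials are orthogonal for a radial minorant of this weight.
	So any section $s=fe$, holomorphic on the ball of half the radius, satisfies
	\begin{equation}\label{eq_local}
		\|s\|_{L^2}^2\geq(1-C/q)\,c_y(\pi/q)^n\big(|f(0)|^2+|df(0)|^2/q\big).
	\end{equation}
	Let $\chi$ be a fixed cut-off function, equal to $1$ on the smaller ball.
	Then $\|\chi e\|_{L^2}^2\leq(1+C/q)c_y(\pi/q)^n$, and $\overline\partial(\chi e)$ is exponentially small in $q$.
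	By H\"ormander's estimate, $\chi e$ becomes holomorphic after a correction which is exponentially small in $L^2$.
	By (\ref{eq_local}), the correction is also exponentially small at $y$.

	Hence $c_yB_F(y)=(1+O(1/q))(q/\pi)^n$, that is, $B_F\,\mu=(1+O(1/q))q^n\omega_t^n/n!$.
	Integration gives the first two claims.
	The squared length of a tangent vector $\zeta$ at $y$ for $q\omega_t+\ddc\log B_F$, divided by its squared length for $\omega_t$, is the supremum of $|df(0)\zeta|^2/(|\zeta|^2B_F(y))$ over unit sections vanishing at $y$.
	By (\ref{eq_local}), it is at most $q+C$.
\end{proof}

In particular, $1\leq B_F\leq Cq^n$.
Hadamard's inequality $|\Det_F(x)|^2\leq\prod B_F(x_b)$ then gives
\begin{equation}\label{eq_had}
	\cE_F\geq-1.
\end{equation}

\subsection{Volumes of sup-norms}

A continuous function $\psi$ defines on $H^0(X,F)$ the sup-norm $\|s\|_\psi^2:=\sup_X|s|^2e^{-q\psi}$.
As in \cite{Fin}, we use John's theorem to fix a Hermitian norm $\|\cdot\|'_\psi$ with
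\begin{equation}\label{eq_john}
	\|\cdot\|'_\psi\leq\|\cdot\|_\psi\leq\sqrt r\,\|\cdot\|'_\psi.
\end{equation}
Choose the basis $s_b$ orthogonal for this norm as well, and put
\begin{equation}
	\lambda_b:=-\frac2q\log\|s_b\|'_\psi,\qquad\cL(\psi):=\frac1r\sum_b\lambda_b.
\end{equation}
The next lemma is a quantitative form of a convexity argument of Donaldson \cite{Don2}.

\begin{lem}\label{lem_sup}
	We have $\cL(\psi)\leq E_t(P_t\psi)+C(\log q+\sup|\psi|)/q$.
\end{lem}
\begin{proof}
	Let $\lambda:=\max\lambda_b$ and $\phi_\tau:=q^{-1}\log\sum_be^{q\tau(\lambda_b-\lambda)}|s_b|^2$.
	This is a smooth subgeodesic, so $E_t(\phi_\tau)$ is convex in $\tau$.
	By Lemma \ref{lem_berg}, $\phi_0\geq0$ and $\MA_t(\phi_0)\leq(1+C/q)B_F\,\mu/r$.
	Hence
	\begin{equation*}
		E_t(\phi_1)\geq\sum_b(\lambda_b-\lambda)\int\frac{|s_b|^2}{B_F}\MA_t(\phi_0)\geq(1+C/q)(\cL(\psi)-\lambda).
	\end{equation*}
	By (\ref{eq_john}), $\phi_1+\lambda\leq\psi+2q^{-1}\log r$, and so $E_t(\phi_1)+\lambda\leq E_t(P_t\psi)+2q^{-1}\log r$.
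	Finally, $1\leq\sup|s_b|^2\leq Cq^n$ implies $|\lambda_b|\leq\sup|\psi|+1$.
	These three estimates prove the lemma.
\end{proof}

\subsection{A lower bound from $L^2$-norms}

The following argument is that of Zhang \cite{Zh} and Berman \cite{B3}, applied to an arbitrary measure on $X^r$.

\begin{prop}\label{prop_lower}
	For any probability measure $\PP$ on $X^r$ of finite entropy, we have
	\begin{equation}
		\int\cE_F\,d\PP\geq E_t^*(\overline{\PP})-C\,\frac{\log q}{q}\,(1+S(\PP)).
	\end{equation}
\end{prop}
\begin{proof}
	Let $\varphi\leq0$ be a smooth K\"ahler potential for $\omega_t$, and let $\phi_\tau$, $\tau\in[0,1]$, be Chen's geodesic \cite{Chen} from $0$ to $\varphi$.
	Then $\dot\phi_0\leq0$ and $\int\dot\phi_0\MA_t(0)=E_t(\varphi)$.
	Put $q':=q-1/t_0$.
	The curvature $q\omega_t+\rho$ of $F-K_X$ is at least $q'\omega_t$.
	Berndtsson's theorem \cite{Bern}, applied to the smooth subgeodesics which approximate $\phi_\tau$, shows that
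	\begin{equation*}
		f(\tau):=-\log\det\Big(\int\langle s_b,s_{b'}\rangle e^{-q'\phi_\tau}d\mu\Big)
	\end{equation*}
	is convex.
	As $f(0)=0$, Lemma \ref{lem_berg} yields
	\begin{equation*}
		f(1)\geq f'(0)=q'\int\dot\phi_0B_F\,d\mu\geq q'r(1+C/q)E_t(\varphi).
	\end{equation*}
	Expanding the determinant gives $\int|\Det_F|^2e^{-q'\sum\varphi(x_b)}d\mu^r=r!\,e^{-f(1)}$.
	With $\nu:=\overline{\PP}$, we deduce from (\ref{eq_gibbs}) that
	\begin{equation*}
		\int\cE_F\,d\PP\geq\frac{q'}{q}\Big((1+C/q)E_t(\varphi)-\int\varphi\,d\nu\Big)-\frac{S(\PP)+\log r}{q}.
	\end{equation*}
	Now let $\varphi$ decrease to $\varphi_{t,\nu}-1$, and apply (P1), (P2) and (\ref{eq_mean}).
\end{proof}

\section{Slater determinants and the energy of measures}\label{sect_slater}

We now turn to upper bounds for $\cE_F$.
Section \ref{sect_net} constructs a sparse family of weights.
In Section \ref{sect_point}, we attach one of them to almost every configuration, and in Section \ref{sect_prod} we treat independent points.
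Section \ref{sect_K} assembles these results into a quantization of the K-energy.

\subsection{A countable family of weights}\label{sect_net}

The weights are Demailly approximations \cite{Dem} with rounded Gram matrices.
For another use of Bergman approximation to measure the size of sets of potentials, see Hisamoto \cite{His}.
Our weights are not uniformly bounded, and part c) below is what controls their size.

\begin{lem}\label{lem_net}
	Let $t\in[0,t_0]$, and let $m$ be an integer larger than a fixed constant.
	Let $\mathcal{U}$ be the set of $u\in\psh(X,\omega_t)$ with $\sup u=0$ and $\int e^{-mu}d\mu<\infty$.
	There are a countable Borel partition $(\mathcal{U}_i)$ of $\mathcal{U}$, smooth functions $\psi_i$ and integers $T_i\geq1$ such that:
	\begin{enumerate}
		\item[a)] for $u\in\mathcal{U}_i$, we have $u\leq\psi_i$ and $\int e^{m(\psi_i-u)}d\mu\leq C_1m^n$;
		\item[b)] $-T_i-1\leq\psi_i\leq1$, $\int e^{-\alpha\psi_i}d\mu\leq C$, and $\sum_i\exp(-C_2m^{2n+1}T_i)\leq1$;
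		\item[c)] $T_i\leq Cm^n(2-E_t(P_t\psi_i))$;
		\item[d)] the functions $e^{m\psi_i}$ span a real vector space of dimension at most $Cm^{2n}$.
	\end{enumerate}
	The constants $C_1,C_2\geq1$ depend only on $(X,L,\omega)$.
\end{lem}
\begin{proof}
	Let $p\leq Cm^n$ be the dimension of $H^0(X,3mL)$.
	We write Hermitian forms on this space as matrices in an $L^2(\mu)$-orthonormal basis.
	For a positive form $Q$, let $B_Q(y):=\sup_{v\neq0}|v(y)|^2/Q(v)$.

	Given $u\in\mathcal{U}$, put $Q_u(v):=\int|v|^2e^{-mu}d\mu$.
	Since $3m\omega+m\,\ddc u\geq m\omega$, the Ohsawa--Takegoshi theorem gives $C_0B_{Q_u}\geq e^{mu}$, with $C_0\geq1$ independent of $m$ and $u$, as in \cite{Dem}.
	Also, $\int B_{Q_u}e^{-mu}d\mu=p$.
	Let $T\geq1$ be the least integer with $\int e^{-mu}d\mu\leq e^{mT}$.
	Then
	\begin{equation}\label{eq_T}
		\int e^{-mu}d\mu\geq e^{m(T-1)},\qquad\mathrm{Id}\leq Q_u\leq Cm^ne^{mT}\,\mathrm{Id}.
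	\end{equation}
	Round the real and imaginary parts of the entries of $Q_u$ to nearest multiples of $1/2p$, by a fixed rule which preserves Hermitian symmetry.
	The resulting form $Q$ satisfies $\|Q-Q_u\|\leq1/2$, and so $Q_u/2\leq Q\leq2Q_u$.
	We partition $\mathcal{U}$ according to the value $i=(Q,T)$, keep only the values that occur, and set
	\begin{equation*}
		T_i:=T,\qquad\psi_i:=m^{-1}\log(2C_0B_Q).
	\end{equation*}
	Parts a) and d) follow at once.
	The bounds on $\psi_i$ in b) follow from (\ref{eq_T}), Lemma \ref{lem_berg} for $3mL$, a) and (P1).
	At most $(Cp\,m^ne^{mT})^{p^2}\leq\exp(Cm^{2n+1}T)$ matrices occur with a given $T$, which proves the rest of b).

	For c), note that by a) and (\ref{eq_T}), there is $y\in X$ with $\psi_i(y)\leq2-T$.
	The function $e^{m\psi_i/2}$ is a supremum of functions $|v|$, where $v\in H^0(X,3mL)$ has $L^2$-norm at most $C$.
	By Cauchy's estimates, it is $e^{Cm}$-Lipschitz.
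	Hence $\psi_i\leq C-T$ on the ball of radius $e^{-mT/2}$ around $y$, whose $\mu$-measure is at least $e^{-nmT}/C$.
	For $\phi:=P_t\psi_i\leq\psi_i$, this gives
	\begin{equation*}
		\log\int e^{-(n+1)m\phi}d\mu\geq m(T-C).
	\end{equation*}
	Since $u\leq\phi\leq1$, we have $0\leq\sup\phi\leq1$.
	By (\ref{eq_MT}) for $\phi-\sup\phi$, the left-hand side is at most $Cm^{n+1}(1-E_t(\phi))+C$.
	This proves c).
\end{proof}

\subsection{The weight of a configuration}\label{sect_point}

Let $F$ be as in (\ref{eq_gen}).
If $\Det_F(x)\neq0$, the sections vanishing at $x_1,\dots,x_{r-1}$ form a line.
We choose a generator $s_x$ with $\sup|s_x|=1$, and put
\begin{equation}
	u_x:=q^{-1}\log|s_x|^2\in\psh(X,\omega_t).
\end{equation}
Let $X^r_\circ$ be the Zariski open set where $\Det_F\neq0$ and the divisor of $s_x$ is smooth.
It is nonempty.
Indeed, $F$ has no base points, so by Bertini's theorem some section $s$ has a smooth divisor $Y$.
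Only multiples of $s$ vanish on $Y$, so there are $r-1$ points of $Y$ at which only multiples of $s$ vanish.
It remains to take $x_r\notin Y$.

From now on, we set
\begin{equation}\label{eq_m}
	m:=\lfloor q^{1/(n+5)}\rfloor,\qquad\varepsilon_q:=q^{-1/(n+6)},\qquad\text{so that}\quad\frac{\log q}{m}\leq C\varepsilon_q.
\end{equation}
As $m<q$, we have $u_x\in\mathcal{U}$ for $x\in X^r_\circ$.
Lemma \ref{lem_net} thus yields a partition of $X^r_\circ$ into the sets $A_i:=\{x:u_x\in\mathcal{U}_i\}$.
We put $\ell_i:=C_2m^{2n+1}T_i/r$, so that
\begin{equation}\label{eq_kraft}
	\sum_ie^{-r\ell_i}\leq1.
\end{equation}
The following estimate is the main technical result of the article.

\begin{prop}\label{prop_key}
	There is a Borel function $W\geq1$ on $X^r_\circ$ with $\int e^{rW}d\mu^r\leq e^{Cr}$ such that, for all $i$ and all $x\in A_i$,
	\begin{gather}
		\cE_F(x)\leq E_t(P_t\psi_i)-\int\psi_i\,d\delta_x+C\varepsilon_qW(x),\label{eq_key1}\\
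		|\cE_F(x)|\leq CW(x),\qquad\ell_i\leq C\varepsilon_qW(x),\qquad\sup|\psi_i|\leq Cm^nW(x).\label{eq_key2}
	\end{gather}
\end{prop}
\begin{proof}
	Put $Z_i(x):=\cE_F(x)-\cL(\psi_i)+\int\psi_i\,d\delta_x$.
	We first prove that
	\begin{equation}\label{eq_exp}
		\int_{A_i}e^{mrZ_i}d\mu^r\leq(C_1m^n)^r.
	\end{equation}
	For $b=1,\dots,r$ and $y\in X$, define
	\begin{equation*}
		K_b(y):=\sup\big\{|s(y)|^2:\ \|s\|'_{\psi_i}\leq1,\ s(x_1)=\dots=s(x_{b-1})=0\big\},
	\end{equation*}
	and $f_b:=e^{m\psi_i}K_b^{-m/q}$.
	For fixed $i$, these functions of $y$ depend only on $x_1,\dots,x_{b-1}$.
	In the dual Hermitian norm, $K_b(x_b)$ is the squared distance from the evaluation at $x_b$ to the span of the previous evaluations.
	So $\prod_bK_b(x_b)$ is the squared Slater determinant of a $\|\cdot\|'_{\psi_i}$-orthonormal basis, namely $e^{qr\cL(\psi_i)}|\Det_F(x)|^2$.
	In other words,
	\begin{equation*}
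		e^{mrZ_i(x)}=\prod_{b=1}^rf_b(x_b).
	\end{equation*}
	Let $\chi_b(x_1,\dots,x_{b-1})$ be the indicator function of the condition $\int f_b\,d\mu\leq C_1m^n$.
	Suppose that $x\in A_i$.
	Then $u_x\leq\psi_i$, and so $\|s_x\|'_{\psi_i}\leq1$ by (\ref{eq_john}).
	Thus $s_x$ competes in the definition of every $K_b$, which gives $f_b\leq e^{m(\psi_i-u_x)}$ on $X$.
	By Lemma \ref{lem_net}a), all the $\chi_b$ equal $1$ at $x$.
	The integral in (\ref{eq_exp}) is therefore at most $\int\prod_b\chi_bf_b(x_b)\,d\mu^r$.
	Integrating in $x_r,x_{r-1},\dots,x_1$, in this order, we obtain (\ref{eq_exp}).

	On $A_i$, we now define
	\begin{equation*}
		W:=1+\max\Big\{0,\ \ mZ_i-\log(C_1m^n)-\ell_i,\ \ -\alpha\int\psi_i\,d\delta_x-\ell_i\Big\}.
	\end{equation*}
	By (\ref{eq_kraft}), (\ref{eq_exp}) and Lemma \ref{lem_net}b), we have $\int e^{rW}d\mu^r\leq e^r(2+C^r)$, as required.
	The definition of $W$ and Lemma \ref{lem_sup} show that on $A_i$, we have $-\int\psi_i\,d\delta_x\leq C(W+\ell_i)$ and
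	\begin{equation}\label{eq_pre}
		\cE_F\leq E_t(P_t\psi_i)-\int\psi_i\,d\delta_x+\frac{W+\ell_i+C\log m}{m}+\frac{C(\log q+T_i)}{q}.
	\end{equation}
	Together with (\ref{eq_had}), this gives $2-E_t(P_t\psi_i)\leq C(W+\ell_i+T_i/q)$.
	By Lemma \ref{lem_net}c),
	\begin{equation*}
		T_i\leq Cm^nW+C\Big(\frac{m^{3n+1}}{r}+\frac{m^n}{q}\Big)T_i.
	\end{equation*}
	Since $q\geq m^{n+5}$ and $r\geq q^n/C$, both fractions are $O(m^{-2})$.
	For large $q$, the last term can be absorbed, and we get $T_i\leq Cm^nW$.
	Consequently, $\ell_i+T_i/q\leq CW/m^2$.
	Now (\ref{eq_key1}) and (\ref{eq_key2}) follow from (\ref{eq_had}), (\ref{eq_m}), (\ref{eq_pre}) and $-T_i-1\leq\psi_i\leq1$.
\end{proof}

By (\ref{eq_gibbs}), any probability measure $\PP$ on $X^r$ of finite entropy satisfies
\begin{equation}\label{eq_W}
	\int W\,d\PP\leq S(\PP)+C.
\end{equation}

\subsection{Independent points}\label{sect_prod}

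We show here that Proposition \ref{prop_lower} is sharp for product measures, uniformly in the measure.

\begin{lem}\label{lem_weight}
	Let $\Ent(\nu)<\infty$ and $r'\geq r$.
	Let $g:X^{r'}\to[0,1]$ be a Borel function whose $\nu^{r'}$-expectation, conditioned on any single coordinate, is at most $\eta$.
	Then for any set $\Gamma$ of $r$ indices,
	\begin{equation}
		\int W(x_\Gamma)\,g(x)\,d\nu^{r'}\leq C\eta\,(1+\Ent(\nu))+1/r.
	\end{equation}
\end{lem}
\begin{proof}
	Write $\nu=f\mu$ and $\Lambda:=C+\frac1r\sum_{b\in\Gamma}\log^+f(x_b)$, with $C$ as in the bound for $\int e^{rW}d\mu^r$.
	Then $\int e^{r(W-\Lambda)}d\nu^{r'}\leq1$, and so $\int(W-\Lambda)^+d\nu^{r'}\leq1/r$.
	Moreover, $\int\Lambda g\,d\nu^{r'}\leq\eta(C+\int\log^+f\,d\nu)$, and $\int\log^+f\,d\nu\leq\Ent(\nu)+1$.
\end{proof}

\begin{prop}\label{prop_prod}
	For any $\nu$ of finite entropy, we have
	\begin{equation}
		\Big|\int\cE_F\,d\nu^r-E_t^*(\nu)\Big|\leq C\varepsilon_q(1+\Ent(\nu)).
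	\end{equation}
\end{prop}
\begin{proof}
	The lower bound is contained in Proposition \ref{prop_lower}.
	For the upper bound, consider
	\begin{equation*}
		g(x):=\sup_{i,\ c\in\mathbb{Q}}\big|\nu\{\psi_i>c\}-\delta_x\{\psi_i>c\}\big|.
	\end{equation*}
	Integration over the level $c$ gives $|\int\psi_i\,d(\nu-\delta_x)|\leq2\sup|\psi_i|\cdot g(x)$.
	By (\ref{eq_leg}) and Proposition \ref{prop_key},
	\begin{equation}\label{eq_VC}
		\cE_F\leq E_t^*(\nu)+C\varepsilon_qW+Cm^nWg.
	\end{equation}
	By Lemma \ref{lem_net}d), the sets $\{\psi_i>c\}$ are positivity sets of functions from a vector space of dimension $v\leq Cm^{2n}$.
	For any such family, and any $\nu$, the Vapnik--Chervonenkis inequality states that $\int g\,d\nu^r\leq C\sqrt{v\log r/r}$, see \cite[Chapters 3 and 4]{DL}.
	Changing one coordinate changes $g$ by at most $1/r$.
	So Lemma \ref{lem_weight} applies with $\eta=Cm^n\sqrt{\log q/r}$.
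	As $r\geq m^{n(n+5)}/C$, we have $m^n(\eta+1/r)\leq C\sqrt{\log q}/m\leq C\varepsilon_q$.
	We conclude by integrating (\ref{eq_VC}) and using (\ref{eq_W}).
\end{proof}

\subsection{Quantization of the K-energy}\label{sect_K}

Let $\beta_0\leq\beta\leq k^{1/(n+6)}$ with $\beta_0$ large, and let $F$ be as in (\ref{eq_F}).
It has the form (\ref{eq_gen}) with $q=j\beta$ and $t=1/\beta$.
By Lemma \ref{lem_berg} and $V_t\leq2^nV_0$, we have $j\geq\lfloor k/3\beta\rfloor$, and hence $q\geq k/4$.
The bundle $kL$ also has the form (\ref{eq_gen}), with $t=0$.
For orthonormal bases,
\begin{equation}\label{eq_H}
	\Xi_{k,\beta}=e^{-NH}\mu^N,\qquad H(x):=\beta\Big(\binom{N}{r}^{-1}\sum_{|\Gamma|=r}\cE_F(x_\Gamma)-\cE_{kL}(x)\Big).
\end{equation}

From now on, $A_i$, $\psi_i$, $\ell_i$ and $u_x$ refer to the bundle $kL$.
Given a probability measure $\PP$ on $X^N$ of finite entropy, we put $p_i:=\PP(A_i)$ and discard the indices with $p_i=0$.
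Let $\PP^{(i)}$ be $\PP$ conditioned on $A_i$, and let $\nu_i$ be its mean.
We set
\begin{equation}
	\theta_i:=E_0^*(\nu_i)-E_0(P_0\psi_i)+\int\psi_i\,d\nu_i.
\end{equation}
By (\ref{eq_leg}), $\theta_i\geq0$.
Finally, we call a Borel set $\Omega\subset X^N$ \emph{$\nu$-typical} if the $\nu^N$-probability of its complement, conditioned on any single coordinate, is at most $1/k$.

\begin{thm}\label{thm_quant}
	With $\kappa$ as in (\ref{eq_kappa}), the following holds.
	\begin{enumerate}
		\item[a)] For any $\PP$ with $S:=S(\PP)<\infty$,
		\begin{equation*}
			S\geq\sum_ip_i\Ent(\nu_i)-C\kappa(1+S),\qquad\int H\,d\PP\geq\sum_ip_i\big(R(\nu_i)+\beta\theta_i\big)-C\kappa(1+S).
		\end{equation*}
		\item[b)] If $\Ent(\nu)<\infty$ and $\PP$ is $\nu^N$ conditioned on a $\nu$-typical set $\Omega$, then
		\begin{equation*}
			|S(\PP)-\Ent(\nu)|+\Big|\int H\,d\PP-R(\nu)\Big|\leq C\kappa(1+\Ent(\nu)).
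		\end{equation*}
	\end{enumerate}
\end{thm}
\begin{proof}
	a) By (\ref{eq_kraft}) and Jensen's inequality, $-\sum p_i\log p_i\leq N\sum p_i\ell_i$.
	Hence (\ref{eq_key2}) and (\ref{eq_W}) give
	\begin{equation}\label{eq_dec}
		\sum_ip_iS(\PP^{(i)})=S-\frac1N\sum_ip_i\log p_i\leq S+C\varepsilon_k(1+S).
	\end{equation}
	The first inequality now follows from (\ref{eq_mean}).
	The sums below converge absolutely, by (\ref{eq_dec}), (\ref{eq_key2}), (\ref{eq_Rbound}) and (P1).
	Integrating (\ref{eq_key1}), we get
	\begin{equation}\label{eq_a1}
		\int\cE_{kL}\,d\PP\leq\sum_ip_i\big(E_0^*(\nu_i)-\theta_i\big)+C\varepsilon_k(1+S).
	\end{equation}
	Next, symmetrize $\PP^{(i)}$ under permutations of the coordinates, and take the marginal on $X^r$.
	The resulting measure $\PP'$ has mean $\nu_i$.
	There are at least $N/2r$ disjoint sets of $r$ indices, so convexity and superadditivity give $S(\PP')\leq2S(\PP^{(i)})$.
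	By Proposition \ref{prop_lower},
	\begin{equation}\label{eq_a2}
		\binom Nr^{-1}\sum_\Gamma\int\cE_F(x_\Gamma)\,d\PP^{(i)}=\int\cE_F\,d\PP'\geq E_{1/\beta}^*(\nu_i)-C\varepsilon_k\big(1+S(\PP^{(i)})\big).
	\end{equation}
	We average (\ref{eq_a2}) with the weights $p_i$, subtract (\ref{eq_a1}) and multiply by $\beta$.
	Proposition \ref{prop_diff} and (\ref{eq_dec}) then yield the second inequality.

	b) For $\Omega=X^N$, the claim follows from Proposition \ref{prop_prod}, applied to $F$ and to $kL$, and from Proposition \ref{prop_diff}.
	In general, $\nu^N(\Omega)\geq1-1/k$, and so any integrable function $h$ satisfies
	\begin{equation*}
		\Big|\int h\,d\PP-\int h\,d\nu^N\Big|\leq\frac2k\int|h|\,d\nu^N+\int_{X^N\setminus\Omega}|h|\,d\nu^N.
	\end{equation*}
	For $h=H$, the right-hand side is at most $C\beta(1+\Ent(\nu))/k$, by the first bound in (\ref{eq_key2}) and Lemma \ref{lem_weight} for both bundles.
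	For $h=\frac1N\sum_b\log\frac{d\nu}{d\mu}(x_b)$, it is at most $C(1+\Ent(\nu))/k$, by the definition of a typical set.
	For the latter $h$, we have $S(\PP)=\int h\,d\PP-N^{-1}\log\nu^N(\Omega)$, which completes the proof.
\end{proof}

\section{Applications to constant scalar curvature metrics}\label{sect_appl}

We deduce here the results of the introduction from Theorem \ref{thm_quant}.
Theorems \ref{thm_lct}, \ref{thm_conv} and \ref{thm_aut} are proved in Sections \ref{sect_thr}, \ref{sect_conv} and \ref{sect_aut} respectively.

\subsection{Log canonical thresholds and coercivity}\label{sect_thr}

Put $c_0:=1-\sigma(X,L)$.
By (\ref{eq_CT}), this is the infimum of the $c\geq0$ for which $c\Ent+R$ is bounded from below.
It is finite by (\ref{eq_Rbound}).

Let $\cC\subset\cP(X)$ be closed and convex, and let $\PP$ be a measure of finite entropy carried by $\{\delta_x\in\cC\}$.
Then all the means $\nu_i$ lie in $\cC$.
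So for $0\leq c\leq c_0+1$, Theorem \ref{thm_quant}a) gives
\begin{equation}\label{eq_convex}
	(c+C_3\kappa)S(\PP)+\int H\,d\PP\geq\inf_{\cC}(c\Ent+R)-C_3\kappa,
\end{equation}
where $C_3$ depends only on $(X,L,\omega)$ and the infimum runs over measures of finite entropy.

\begin{proof}[Proof of Theorem \ref{thm_lct}]
	Put $c_1:=1/\lct(X^N,\Delta_{k,\beta})$.
	On a log resolution, one sees that for $c>0$, the function $e^{-NH/c}$ is integrable if and only if $c>c_1$.
	By (\ref{eq_gibbs}), this holds if and only if $cS(\PP)+\int H\,d\PP$ is bounded from below over all $\PP$ of finite entropy.

	If $c_0<c<c_0+1$, then (\ref{eq_convex}) with $\cC=\cP(X)$ gives $c+C_3\kappa>c_1$.
	Hence $c_1\leq c_0+C_3\kappa$.

	If $c>c_1$, then $c\Ent(\nu)+\int H\,d\nu^N$ is bounded from below independently of $\nu$.
	By Theorem \ref{thm_quant}b), so is $(c+C\kappa)\Ent(\nu)+R(\nu)$.
	Hence $c_0\leq c_1+C\kappa$.

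	This proves (\ref{eq_kappa}).
	The equivalence of a) and b) follows from the discussion after (\ref{eq_Rbound}).
\end{proof}

\subsection{Convergence of the point processes}\label{sect_conv}

We fix an admissible sequence $\beta_k$, so that $\kappa\to0$.
Suppose that $\cM\geq s\Ent-C$ on a closed convex set $\cC$, for fixed $s\in\,]0,1[$ and $C$.
Then (\ref{eq_gibbs}), and (\ref{eq_convex}) with $c=1-C_3\kappa$, show that for large $k$,
\begin{equation}\label{eq_upper}
	-\frac1N\log\Xi_{k,\beta_k}\{\delta_x\in\cC\}\geq(1-C'\kappa)\inf_{\cC}\cM-C'\kappa,
\end{equation}
where $C'$ depends only on $s$, $C$ and $C_3$.
We state the convergence result in a form which also covers Theorem \ref{thm_aut}.

\begin{prop}\label{prop_conv}
	Let $\omega_*\in c_1(L)$ be a cscK metric, with normalized volume form $\nu_*$.
	Let $\cC_k\ni\nu_*$ be closed convex subsets of $\cP(X)$ such that:
	\begin{enumerate}
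		\item[i)] for fixed $s\in\,]0,1[$ and $C$, and for large $k$, we have $\cM\geq s\Ent-C$ on $\cC_k$;
		\item[ii)] any sequence $\nu'_k\in\cC_k$ with $\cM(\nu'_k)\to\min\cM$ converges weakly to $\nu_*$;
		\item[iii)] the set $\Omega_k:=\{\delta_x\in\cC_k\}$ is $\nu_*$-typical for large $k$.
	\end{enumerate}
	Then $\Xi_{k,\beta_k}(\Omega_k)<\infty$ for large $k$.
	For the normalized restriction $\PP_k$ of $\Xi_{k,\beta_k}$ to $\Omega_k$, we have $\delta_x\to\nu_*$ and $\frac1k[Y_x]\to\omega_*$ in probability.
\end{prop}
\begin{proof}
	By i), (\ref{eq_gibbs}) and (\ref{eq_convex}) with $c=1-s$, the function $e^{-NH}$ lies in $L^p(\Omega_k)$ for some $p>1$ when $k$ is large.
	So $\PP_k$ is defined and has finite entropy.
	By iii), (\ref{eq_gibbs}) and Theorem \ref{thm_quant}b),
	\begin{equation}\label{eq_free}
		S(\PP_k)+\int H\,d\PP_k=-\frac1N\log\Xi_{k,\beta_k}(\Omega_k)\leq\min\cM+o(1).
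	\end{equation}
	If a closed convex set $\cC$ does not contain $\nu_*$, then $\liminf_k\inf_{\cC\cap\cC_k}\cM>\min\cM$ by ii).
	By (\ref{eq_upper}) and (\ref{eq_free}), we get $\PP_k\{\delta_x\in\cC\}\to0$.
	Finitely many such sets cover the complement of any open neighborhood of $\nu_*$.
	Hence $\delta_x\to\nu_*$ in probability.

	Comparing (\ref{eq_free}) with (\ref{eq_convex}) for $c=1-s$, we see that $S(\PP_k)$ is bounded.
	Then (\ref{eq_free}) and Theorem \ref{thm_quant}a), applied to $\PP_k$, give
	\begin{equation*}
		\sum_ip_i\big(\cM(\nu_i)-\min\cM+\theta_i\big)\to0.
	\end{equation*}
	By Markov's inequality, there are $\eta_k\to0$ such that, with probability tending to one, $x$ lies in a set $A_i$ with
	\begin{equation}\label{eq_good}
		\cM(\nu_i)\leq\min\cM+\eta_k,\qquad\theta_i\leq\eta_k.
	\end{equation}
	It suffices to prove that $\frac1k[Y_x]\to\omega_*$ for any choice, for each large $k$, of such an index $i$ and of a point $x\in A_i$.

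	We have $\nu_i\in\cC_k$.
	By i), ii) and (\ref{eq_good}), the measures $\nu_i$ have bounded entropy and tend to $\nu_*$.
	By (P4), $I_0(\varphi_{0,\nu_i},\varphi_*)\to0$, where $\varphi_*:=\varphi_{0,\nu_*}$.
	Put $\phi:=P_0\psi_i$.
	Since $\phi\leq\psi_i$, inequality (\ref{eq_IJ}) gives $I_0(\varphi_{0,\nu_i},\phi)\leq(n+1)\theta_i$.
	Thus $I_0(\phi,\varphi_*)\to0$ by (P3).
	Now $V_0I_0(\phi,\varphi_*)$ dominates the Dirichlet integral of $\phi-\varphi_*$ for the metric $\omega_*$, and so $\omega+\ddc\phi\to\omega_*$.

	Finally, $u_x\leq\phi\leq\psi_i$, and $\int(\psi_i-u_x)\,d\mu\leq m^{-1}\log(C_1m^n)\to0$ by Lemma \ref{lem_net}a) and Jensen's inequality.
	So $\phi-u_x\to0$ in $L^1$.
	The Poincar\'e--Lelong formula then gives $\frac1k[Y_x]=\omega+\ddc u_x\to\omega_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_conv}]
	Here $\cM\geq s\Ent-C$ on all of $\cP(X)$, for some $s\in\,]0,1[$.
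	Since $\Ent$ is lower semicontinuous and $R$ is continuous on its sublevel sets, $\cM$ is lower semicontinuous.
	By Theorem \ref{thm_CC}, its only minimizer is $\nu_*$.
	So Proposition \ref{prop_conv} applies with $\cC_k=\cP(X)$.
	This proves the finiteness of the mass and b); formula (\ref{eq_formula}) follows because the currents $\frac1k[Y_x]$ have constant mass.

	By the equivalence of the Laplace and large deviation principles \cite[Theorem 1.2.3]{DE}, part a) follows once we show that for every continuous $\Phi:\cP(X)\to\mathbb{R}$,
	\begin{equation}\label{eq_laplace}
		-\frac1N\log\int e^{-N\Phi(\delta_x)}\,d\Xi_{k,\beta_k}\to\inf(\cM+\Phi).
	\end{equation}
	Take $\PP=\nu^N$ in (\ref{eq_gibbs}).
	By Theorem \ref{thm_quant}b) and the law of large numbers, the upper limit in (\ref{eq_laplace}) is at most $\cM(\nu)+\Phi(\nu)$, for any $\nu$.
	Conversely, cover $\cP(X)$ by finitely many closed convex sets on which $\Phi$ oscillates by at most $\epsilon$, and apply (\ref{eq_upper}) to each of them.
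	This shows that the lower limit is at least $\inf(\cM+\Phi)-\epsilon$.
\end{proof}

\subsection{Continuous automorphisms}\label{sect_aut}

We now work in the setting of Theorem \ref{thm_aut}.
Thus $\omega$ is $U$-invariant, and $\cM$ is $G$-invariant because the Futaki invariant vanishes.
The relation between the moment constraint and minima of the energy along orbits, used below, appears in \cite{ABS} for Fano manifolds.

For $g\in G$, define $\varphi_g$ by $g^*\omega=\omega+\ddc\varphi_g$ and $E_0(\varphi_g)=0$.
The map $\phi\mapsto\phi\circ g+\varphi_g$ preserves $E_0$.
Therefore
\begin{equation}\label{eq_cocycle}
	\varphi_{g'g}=\varphi_{g'}\circ g+\varphi_g,\qquad E_0^*(g_*\nu)=E_0^*(\nu)+\int\varphi_g\,d\nu.
\end{equation}
Each $g$ lies in $U\exp(\sqrt{-1}\xi)$ for a unique $\xi\in\operatorname{Lie}U$, and we write $\varphi_\xi:=\varphi_g$.
The path $\tau\mapsto\varphi_{\tau\xi}$ is a smooth Mabuchi geodesic.
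Its initial speed is the normalized Hamiltonian of $\xi$, up to a universal factor which we absorb into $\mom$.
Hence, for $\nu\in\cP(X)$, the function $\tau\mapsto\int\varphi_{\tau\xi}\,d\nu$ is convex, vanishes at $0$, and has derivative $\langle\mom(\nu),\xi\rangle$ there.
It is strictly convex if $\xi\neq0$ and $\nu$ is a volume form.
As $\mom(\mu)=0$, there is $\epsilon_0>0$ such that
\begin{equation}\label{eq_proper}
	\int\varphi_\xi\,d\mu\geq\epsilon_0|\xi|\qquad\text{for }|\xi|\geq1.
\end{equation}

\begin{lem}\label{lem_orbit}
	Each $G$-orbit of smooth volume forms meets $\{\mom=0\}$ in exactly one $U$-orbit.
	Moreover, there is $\eta_0>0$ such that every smooth volume form $\nu$ with $|\mom(\nu)|\leq2\eta_0$ satisfies $E_0^*(\nu)\leq C(1+\inf_gE_0^*(g_*\nu))$.
\end{lem}
\begin{proof}
	By (\ref{eq_IJ}) and (\ref{eq_cocycle}), we have $\int\varphi_\xi\,d\mu\leq I_0(0,\varphi_\xi)$ and $I_0(\varphi_{0,\nu},\varphi_\xi)\leq(n+1)E_0^*(g_*\nu)$.
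	With (\ref{eq_proper}) and (P3), this gives
	\begin{equation}\label{eq_xi}
		|\xi|\leq C\big(1+E_0^*(\nu)+E_0^*(g_*\nu)\big).
	\end{equation}
	So $E_0^*$ attains its minimum on each orbit, and $\mom$ vanishes there by (\ref{eq_cocycle}).
	Conversely, if $\mom(\nu)=0$, strict convexity gives $E_0^*(g_*\nu)>E_0^*(\nu)$ for $g\notin U$.
	This proves the first claim.
	For the second, convexity and (\ref{eq_cocycle}) give $E_0^*(\nu)\leq E_0^*(g_*\nu)+|\mom(\nu)|\,|\xi|$, and we conclude by (\ref{eq_xi}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_aut}]
	Assume first that a cscK metric exists.
	By Theorem \ref{thm_CC}, Lemma \ref{lem_orbit}, the discussion after (\ref{eq_Rbound}) and approximation, there is $s\in\,]0,1[$ such that
	\begin{equation}\label{eq_slice}
		\cM\geq s\Ent-C\qquad\text{on }\{|\mom|\leq\eta_0\}.
	\end{equation}
	Put $c:=1-s/2$.
	By (\ref{eq_gibbs}) and (\ref{eq_convex}), the function $e^{-NH/c}$ is integrable on $\{|\mom(\delta_x)|\leq\eta_0\}$ for large $k$.
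	The set of points near which it is integrable is open, and it is $G$-invariant because $\Delta_{k,\beta}$ is.
	This set contains $\{\mom(\delta_x)=0\}$, and therefore all of $(X^N)^{ss}$.
	This proves (\ref{eq_ss}).

	By the Matsushima--Lichnerowicz theorem, some cscK volume form $\nu$ is $U$-invariant.
	By the proof of Lemma \ref{lem_orbit}, the elements $g$ with $\mom(g_*\nu)=0$ form a single coset $Ug_0$.
	This coset is stable under right multiplication by $U$, so $g_0Ug_0^{-1}=U$.
	Hence $\nu_*:=(g_0)_*\nu$ is $U$-invariant.
	By Theorem \ref{thm_CC}, it is the only minimizer of $\cM$ with $\mom=0$.

	We now apply Proposition \ref{prop_conv} to $\cC_k:=\{|\mom|\leq k^{-1/3}\}$.
	Condition i) is (\ref{eq_slice}).
	Condition ii) holds since, by (\ref{eq_slice}), $\cM$ is lower semicontinuous on $\{|\mom|\leq\eta_0\}$.
	Condition iii) follows from Hoeffding's inequality, as $Nk^{-2/3}\geq k^{1/3}/C$.
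	This proves the convergence statement.

	Conversely, assume (\ref{eq_ss}).
	Then there is $c\in\,]0,1[$ such that $e^{-NH/c}$ is locally integrable on $(X^N)^{ss}$ for all large $k$.
	Fix $\eta\in\,]0,1[$, and consider the compact set
	\begin{equation*}
		\Omega:=\Big\{x\in X^N:\ \int\varphi_\xi\,d\delta_x\geq\epsilon_0\eta/2\ \text{ whenever }|\xi|=1\Big\}.
	\end{equation*}
	For $x\in\Omega$, convexity along rays shows that $g\mapsto\int\varphi_g\,d\delta_x$ attains its minimum.
	At a minimum, $\mom(g_*\delta_x)=0$ by (\ref{eq_cocycle}).
	Thus $\Omega\subset(X^N)^{ss}$, and $e^{-NH/c}$ is integrable on $\Omega$.

	Let $\nu$ be a smooth volume form with $\mom(\nu)=0$, and put $\nu':=(1-\eta)\nu+\eta\mu$.
	By convexity and (\ref{eq_proper}), we have $\int\varphi_\xi\,d\nu'\geq\epsilon_0\eta$ for $|\xi|=1$.
	Apply Hoeffding's inequality to $\varphi_\xi$, for $\xi$ in a sufficiently fine finite net of the unit sphere.
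	It shows that $\Omega$ is $\nu'$-typical as soon as $k$ exceeds a bound which depends on $\eta$ but not on $\nu$.
	By (\ref{eq_gibbs}) and Theorem \ref{thm_quant}b),
	\begin{equation}\label{eq_nuprime}
		(c+C\kappa)\Ent(\nu')+R(\nu')\geq-C_{k,\eta},
	\end{equation}
	where $C_{k,\eta}$ does not depend on $\nu$, and $C$ does not depend on $\nu$, $k$ or $\eta$.
	We have $\Ent(\nu')\leq\Ent(\nu)$.
	Since the potentials are nonpositive, (P1) and (P2) give
	\begin{equation*}
		I_0(\varphi_{0,\nu},\varphi_{0,\nu'})=\eta\int(\varphi_{0,\nu}-\varphi_{0,\nu'})\,d(\mu-\nu)\leq C\eta\,(1+\Ent(\nu)).
	\end{equation*}
	By Lemma \ref{lem_holder}, $R(\nu')\leq R(\nu)+C\eta^a(1+\Ent(\nu))$.

	We fix first $\eta$ and then $k$ so that $s:=1-c-C\kappa-C\eta^a>0$.
	Then (\ref{eq_nuprime}) shows that $\cM-s\Ent$ is bounded from below on smooth volume forms with $\mom=0$.
	Every $G$-orbit of smooth volume forms contains such a form, by Lemma \ref{lem_orbit}.
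	Using (P1) and the $G$-invariance of $\cM$, we obtain (\ref{eq_coer}).
	So $c_1(L)$ contains a cscK metric, by Theorem \ref{thm_CC}.
\end{proof}

\end{document}
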